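# A converse to the chi-square limit for Studentized means and empirical likelihood

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence regions for a vector mean based on Hotelling's $T^2$ or on empirical likelihood (EL) are calibrated by a chi-square limit. This paper determines exactly when that limit holds. For i.i.d. observations in $\mathbb R^d$, with no symmetry or moment assumption, we consider three statements: the multivariate Student statistic is asymptotically standard normal, $T^2$ is asymptotically $\chi^2_d$, and the EL log-ratio is asymptotically $\chi^2_d$. Each holds if and only if the observations have mean zero and lie in the generalized domain of attraction of the normal law. This settles the multivariate converse problem for the Student statistic, which Giné and Götze solved for symmetric laws. The EL converse appears to be new in every dimension. The equivalence extends to triangular arrays and, when it fails, EL regions undercover at arbitrarily high confidence levels. The proofs use the concave criteria that define the statistics, a normalization for each block length, and a positive definiteness property of the hat matrix.

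*Key words:* Domain of attraction, empirical likelihood, Hotelling's statistic, self-normalization, Wilks' theorem.

## 1. Introduction

Logan, Mallows, Rice and Shepp [14] conjectured that Student's statistic for i.i.d. real data is asymptotically standard normal exactly when the data have mean zero and are attracted to the normal law. Griffin and Mason [7] proved necessity for symmetric laws, and Giné, Götze and Mason [6] proved it in general; see [2] for other limit laws and [19] for triangular arrays.

For vectors, the corresponding class is the generalized domain of attraction of the normal law (GDAN), in which sums may be normed by matrices [8, 15]. Centered laws in GDAN are known to give the usual limits for Hotelling's statistic and the multivariate Student statistic [22, 23]. The converse has required extra structure. Giné and Götze [5] proved it for symmetric laws and left the general case open; see also [18] for special classes of laws and [16] for Lévy processes. For empirical likelihood (EL), Owen [21] obtained the chi-square limit under finite variance, and weaker sufficient conditions appear in [1, 9]. We know of no converse for EL, even with real data.

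This paper proves both converses in every dimension. For the Student statistic, only the limit law of its length is needed. For EL, it is enough that the confidence regions be asymptotically conservative at all high levels. The law of the data may change with the sample size, and no stochastic compactness is assumed.

A converse cannot start from the usual expansion of the Lagrange multiplier. That expansion presupposes that no observation is influential, which is part of what must be proved. Nordman, Bunzel and Lahiri [20] met a failure of the same expansion in an EL for time series. They used blocks of all lengths in place of a single length, and analyzed the log-ratio directly as the value of a convex optimization problem, an analysis that we adapt for Theorem 3(ii). Here we likewise handle both statistics through their criteria, and we normalize the data separately for each block length by minimizing a logarithmic criterion.

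The further ingredient for Hotelling's statistic is a finite-sample inequality, Theorem 1. The plan of using the second moment of the Student statistic to remove the effects of asymmetry, and the fourth to bound the influence of single observations, comes from [6].

Section 2 states the results, Section 3 gives examples and Section 4 lists some remaining questions. All proofs are in Section 5.

We first recall the statistics. Let $X_1,\ldots,X_n$ be i.i.d. copies of $X\in\mathbb R^d$, take the hypothesized mean to be zero, and write
$$S_m=\sum_{i=1}^mX_i,\qquad V_m=\sum_{i=1}^mX_iX_i',\qquad \hat\Sigma_n=\frac{V_n-S_nS_n'/n}{n-1}.$$
The Student statistic is $t_n=(n\hat\Sigma_n)^{-1/2}S_n$, with the symmetric square root, and Hotelling's statistic is $T_n^2=|t_n|^2$. If $\hat\Sigma_n$ is singular, set $t_n=0$ and $T_n^2=\infty$. Define
$$Q_n=\sup_{\lambda\in\mathbb R^d}\sum_{i=1}^n\{2\lambda'X_i-(\lambda'X_i)^2\}\in[0,n].\tag{1}$$
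When $V_n$ is nonsingular,
$$Q_n=S_n'V_n^{-1}S_n,\qquad T_n^2=\frac{(n-1)Q_n}{n-Q_n}.\tag{2}$$
The EL ratio $\mathcal R_n$ is the supremum of $\prod_i np_i$ over probability vectors satisfying $\sum_ip_iX_i=0$, and is zero if there are none. By convex duality,
$$W_n\equiv-2\log\mathcal R_n=2\sup_{\lambda\in\mathbb R^d}\sum_{i=1}^n\log(1+\lambda'X_i)\in[0,\infty],\tag{3}$$
where $\log u=-\infty$ for $u\le0$. Both $Q_n$ and $W_n$ are unchanged by nonsingular linear transformations of the data.

## 2. Characterization of the chi-square limit

### 2.1. Normalization at each block length

The dimension $d$ is fixed. Unless stated otherwise, the law of $X$ may depend on $n$, and $n$ may be restricted to any infinite set of integers. We make one assumption.

**Assumption (A).** $P(\det V_n>0)\to1$ as $n\to\infty$.

For a fixed law, (A) says only that $X$ is not confined to a proper linear subspace.

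Since no moments are assumed, there may be no covariance matrix with which to standardize the data. For a block length $\ell$, not necessarily an integer, we use instead a nonsingular matrix $B_\ell$ such that
$$\ell\,\mathrm E\frac{xx'}{1+|x|^2}=I,\qquad x=B_\ell X.\tag{4}$$
This is an M-functional of scatter of the kind studied in [12, 17]. Lemma 1 shows that it exists for the lengths we need.

The standardized data allow us to add a penalty $-|\lambda|^2$ to the criterion (1). For each fixed ratio $\ell/n$, the penalized statistic has bounded moments whenever $Q_n$ is tight, although $Q_n$ itself may not (Example 2). As $\ell/n\to0$, the effect of the penalty disappears. The proof uses both facts, and so requires the whole family of normalizations.

### 2.2. Main distributional results

We begin with the finite-sample properties of the penalized statistic. Let $H^{(m)}$ be the $m\times m$ matrix with entries $H^{(m)}_{ij}=X_i'(I+V_m)^{-1}X_j$, and put
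$$q_m=S_m'(I+V_m)^{-1}S_m,\qquad U_m=\sum_{i\ne j}H^{(m)}_{ij},\qquad \Lambda_m=\sum_i\big(H^{(m)}_{ii}\big)^2.$$
Then $0\le H^{(m)}\le I$, $\operatorname{tr}H^{(m)}\le d$ and $q_m=U_m+\operatorname{tr}H^{(m)}$.

**Theorem 1.** *Let $X_1,X_2,\ldots$ be i.i.d. with any law on $\mathbb R^d$, and let $m\ge2$.*

*(i) $\mathrm EU_m\ge0$. Consequently, $\mathrm EQ_m\ge\mathrm E\operatorname{rank}V_m$.*

*(ii) We have*
$$2\,\mathrm E\Lambda_m\le2\,\mathrm Eq_m-\mathrm EU_m^2+8\big\{\mathrm E(q_{m-1}+d)^3\;\mathrm EU_{m+1}\big\}^{1/2}.\tag{5}$$

For symmetric laws, the last term of (5) vanishes. The theorem shows that, in general, the single nonnegative number $\mathrm EU_{m+1}$ controls the effect of asymmetry. When $d=1$, positivity follows from $1/v=\int_0^\infty e^{-sv}\,ds$, the device used in [6]. In higher dimensions we show that an off-diagonal entry of $H^{(m)}$, given the other observations, is a positive definite kernel in its two observations.

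**Theorem 2.** *Under (A), the following are equivalent as $n\to\infty$:*

*(i) $A_nS_n\xrightarrow{d}N(0,I)$ for some nonrandom $d\times d$ matrices $A_n$;*

*(ii) $t_n\xrightarrow{d}N(0,I)$;*

*(iii) $T_n^2\xrightarrow{d}\chi^2_d$;*

*(iv) $T_n^2$ converges in law to a variable with mean $d$, variance $2d$ and finite third moment;*

*(v) $W_n\xrightarrow{d}\chi^2_d$;*

*(vi) $\limsup_nP(W_n>w)\le P(\chi^2_d>w)$ for all sufficiently large $w$.*

A fixed law belongs to GDAN if $A_n(S_n-a_n)\xrightarrow{d}N(0,I)$ for some nonrandom matrices $A_n$ and vectors $a_n$. The next statement answers the question left open in [5].

**Corollary 1.** *Suppose the law of $X$ is fixed and is not confined to a proper linear subspace. Then each statement in Theorem 2 holds if and only if $X\in\mathrm{GDAN}$ and $\mathrm EX=0$.*

**Remark 1.** Since (iii) does not involve a square root, necessity also holds for Studentization by the Cholesky root or any other root. Theorem 2 applies without change when $X_i$ is a vector of estimating functions evaluated at a hypothesized parameter.

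### 2.3. Empirical likelihood outside the normal domain

The next result describes how EL behaves when condition (i) of Theorem 2 fails. For a Lévy process $L$ in $\mathbb R^d$, let $\Sigma$ be its Gaussian covariance and $\Delta_j$ its jumps on $[0,1]$. Its quadratic variation is $[L]_1=\Sigma+\sum_j\Delta_j\Delta_j'$. Define
$$g(\lambda)=\lambda'L_1-\tfrac12\lambda'\Sigma\lambda+\sum_j\{\log(1+\lambda'\Delta_j)-\lambda'\Delta_j\}$$
on the set $\mathcal D=\{\lambda:1+\lambda'\Delta_j>0\text{ for all }j\}$.

**Theorem 3.** *Assume (A).*

*(i) If condition (i) of Theorem 2 fails, there is a $c>0$ such that*
$$\limsup_{n\to\infty}P(W_n>w)\ge\exp\big(-w/2+c\sqrt w\big)$$
*for an unbounded set of values $w$.*

*(ii) If $A_nS_n\xrightarrow{d}L_1$ for nonrandom $A_n$, and $[L]_1$ is almost surely nonsingular, then $W_n\xrightarrow{d}2\sup_{\mathcal D}g$ in $[0,\infty]$.*

The chi-square tail has order $w^{d/2-1}e^{-w/2}$. Along the values in part (i), the ratio of actual to nominal noncoverage therefore tends to infinity. Part (ii) is the analog, for Lévy processes, of the Brownian limit theorem in [20].

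### 2.4. Extensions

For a fixed law, information is available at every block length. This gives tail bounds and reduces the characterization to two moments.

**Theorem 4.** *Let the law of $X$ be as in Corollary 1.*

*(i) If $\{Q_n\}_{n\ge1}$ is tight, there are $c,C>0$ such that $P(Q_n>w)\le Ce^{-cw}$ for all $n$ and $w\ge0$.*

*(ii) The statements of Theorem 2 hold if and only if $\mathrm EQ_n\to d$ and $\operatorname{Var}Q_n\to2d$.*

*(iii) If they hold, then $w_n^{-1}\log P(T_n^2\ge w_n)\to-1/2$ whenever $w_n\to\infty$ and $w_n=o(n)$.*

Part (i) is in [6] for $d=1$, and uniform integrability for vectors is studied in [5]. Dembo and Shao [3] proved the conclusion of part (iii) under a condition that makes the truncated variances comparable in all directions. Here it holds for every centered law in GDAN.

Because Theorem 2 allows triangular arrays, it also covers other sampling schemes.

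**Corollary 2.** *(i) Let $L$ be a Lévy process in $\mathbb R^d$, and let $s_j>0$ be any times with $P(\det[L]_{s_j}>0)\to1$. Then $L_{s_j}'[L]_{s_j}^{-1}L_{s_j}\xrightarrow{d}\chi^2_d$ if and only if $A_jL_{s_j}\xrightarrow{d}N(0,I)$ for some nonrandom $A_j$.*

*(ii) Theorem 2 remains true if $X_1,\ldots,X_n$ are sums over equally long blocks of a stationary sequence, separated by gaps $k_n$ for which the $\beta$-mixing coefficients satisfy $n\beta(k_n)\to0$.*

Part (i) includes the small-time setting of [16], with no symmetry assumption. Part (ii) gives a necessary and sufficient condition for the chi-square limit of blockwise EL [13] with separated blocks.

## 3. Examples

**Example 1.** The converse does not reduce to the coordinates. Let $\xi$ be standard normal, let $\zeta$ be an independent Cauchy variable, and take $X=(\xi,\xi+\zeta/n)'$. The Student statistic of each coordinate is asymptotically standard normal. By linear invariance, however, $T_n^2$ and $W_n$ are those of the fixed law of $(\xi,\zeta)'$, which has no mean. By Corollary 1, neither has a $\chi^2_2$ limit.

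**Example 2.** For arrays, the moments of $Q_n$ need not converge. Let $d=1$ and $k=\frac12\log n$. Let $X=\pm n$ with probability $k/(2n)$ each, and $X=1$ otherwise. Then $S_n/(n\sqrt k)\xrightarrow{d}N(0,1)$, so $Q_n\xrightarrow{d}\chi_1^2$. But $Q_n=n$ when all observations equal one, so
$$\mathrm EQ_n\ge n(1-k/n)^n\sim\sqrt n.$$
This is why Theorem 1 is applied to a penalized statistic.

**Example 3.** Rare observations can cause undercoverage through their absence from the sample. Let $X=\xi+\sqrt n\,(\zeta-r/n)$, where $\xi$ is standard normal and $\zeta$ is an independent Bernoulli variable with mean $r/n$, for fixed $r>0$. Then $X$ has mean zero and bounded variance. Theorem 3(ii) applies with
$$g(\lambda)=\lambda(\xi-r)-\lambda^2/2+N\log(1+\lambda),$$
where $N$ is an independent Poisson variable with mean $r$. On $\{N=0\}$, the limit of $W_n$ is $(\xi-r)^2$. Its tail is thus at least $\exp\{-w/2+r\sqrt w-O(\log w)\}$, in agreement with Theorem 3(i).

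## 4. Conclusions

Hotelling's statistic and the EL log-ratio have chi-square limits under exactly the same condition: the sum must be asymptotically standard normal after some nonrandom linear transformation. Both methods remove the need to know that transformation. Neither extends the chi-square limit to laws for which it does not exist.

Three questions are not settled here. Our two converse arguments use the particular forms of (1) and (3), and do not cover other generalized EL criteria such as exponential tilting. We do not determine which fixed laws in $\mathbb R^d$ give some other limit for $T_n^2$, as [2] does for $d=1$. Finally, although Theorem 1 holds for all $m$ and $d$, the limit theorems require $d$ to be fixed.

## 5. Proofs of main results

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, and $\bar x=x1\{|x|\le1\}$. For transformed observations $x_i$, put
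$$\bar S_m=\sum_{i\le m}\bar x_i,\qquad\bar V_m=\sum_{i\le m}\bar x_i\bar x_i',\qquad N_m=\#\{i\le m:|x_i|>1\}.$$

We use the classical normal convergence criterion [11, Chapters 5 and 15]. For i.i.d. rows, $\sum_{i\le n}x_i\xrightarrow{d}N(0,I)$ if and only if
$$nP(|x|>\varepsilon)\to0\ \text{ for all }\varepsilon>0,\qquad n\mathrm E\bar x\to0,\qquad n\mathrm E\bar x\bar x'\to I.\tag{6}$$
These conditions imply $n\mathrm E|\bar x|^3\to0$.

Each summand in (1) is at most one and at most $2\lambda'x_i$. Subtracting $\kappa|\lambda|^2$ from the criterion therefore gives, for statistics computed from the $x_i$,
$$S_m'(\kappa I+V_m)^{-1}S_m\le N_m+|\bar S_m|^2/\kappa,\qquad\kappa>0.\tag{7}$$

**Lemma 1.** *If $\ell P(u'X\ne0)>d$ for every unit vector $u$, then (4) has a nonsingular solution $B_\ell$.*

*Proof.* For positive definite $M$, let
$$\Phi(M)=\ell\,\mathrm E\log\frac{1+X'MX}{1+|X|^2}-\log\det M.$$
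The integrand and its derivative in $M$ are bounded in $X$, locally uniformly in $M$. Thus $\Phi$ is finite and differentiable. By compactness of the unit sphere, there are $\delta\in(0,1)$ and $d'>d$ such that
$$\ell P(|u'X|\ge\delta,\ |X|\le1/\delta)\ge d'\quad\text{for every unit }u.$$

Put $a=\log^+\lambda_{\max}(M)$ and $c=\log^+(1/\lambda_{\min}(M))$, and let $u$ be a leading unit eigenvector of $M$. On the event just displayed, the integrand is at least $a-C_\delta$. Everywhere, it is at least $-\min\{c,\log(1+|X|^2)\}$. Also $-\log\det M\ge c-da$. Hence
$$\Phi(M)\ge(d'-d)a+c-\ell\,\mathrm E\min\{c,\log(1+|X|^2)\}-\ell C_\delta.$$
The expectation is $o(c)$ as $c\to\infty$, by dominated convergence. So $\Phi(M)\to\infty$ as $a+c\to\infty$, and $\Phi$ has a minimizer. At this point, $\ell\,\mathrm E\{XX'/(1+X'MX)\}=M^{-1}$. Take $B_\ell=M^{1/2}$. $\square$

Since $P(\det V_n=0)\ge P(u'X=0)^n$, assumption (A) implies $n\inf_{|u|=1}P(u'X\ne0)\to\infty$. For each fixed $K$, the matrix $B_{n/K}$ thus exists for all large $n$.

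**Lemma 2.** *Assume (A), fix $K\ge1$, and compute all statistics from $x_i=B_{n/K}X_i$.*

*(i) For large $n$, $n\mathrm E\min(|x|^2,1)\le2Kd$ and $P\{V_{n-2}\ge(K/2)I\}\ge1-16d/K$.*

*(ii) If $Q_n$ is tight, then $n|\mathrm E\bar x|$ and $\max_{m\le n}\mathrm Eq_m^4$ are bounded in $n$.*

*Proof.* The first bound follows by taking traces in (4). Next,
$$V_{n-2}\ge\tilde V\equiv\sum_{i\le n-2}\frac{x_ix_i'}{1+|x_i|^2},\qquad \mathrm E\tilde V=(1-2/n)KI,\qquad \mathrm E|\tilde V-\mathrm E\tilde V|^2\le Kd.$$
For $n\ge8$, Chebyshev's inequality at deviation $K/4$ completes part (i).

By part (i), $\bar S_n=n\mathrm E\bar x+O_p(1)$ and $\operatorname{tr}\bar V_n=O_p(1)$. Also $P(N_n=0)\ge(1-2Kd/n)^n$ is bounded away from zero. On $\{N_n=0\}$, we have $|\bar S_n|^2\le Q_n\operatorname{tr}\bar V_n$. Tightness of $Q_n$ therefore forces $n|\mathrm E\bar x|$ to be bounded.

Now $N_m$ and the coordinates of $\bar S_m$ are sums of independent terms bounded by one. Their means and variances are bounded uniformly in $m\le n$ and $n$. Bernstein's inequality bounds all their moments, and (7) with $\kappa=1$ completes part (ii). $\square$

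**Proof of Theorem 1.** For $m\ge1$, let $\mathrm E_*$ denote expectation given $X_1,\ldots,X_{m-1}$. Put
$$G=(I+V_{m-1})^{-1/2},\qquad z_i=GX_i\ (i<m),\qquad y=GX_m,\qquad\tilde y=GX_{m+1}.$$
For $k\ge0$, define the tensors
$$\varphi_k(y)=\frac{y^{\otimes(2k+1)}}{(1+|y|^2)^{k+1}},\qquad\mu_k=\mathrm E_*\varphi_k(y).$$

If $J$ is the Gram matrix of $y,\tilde y$, the last $2\times2$ diagonal block of $H^{(m+1)}$ is $I-(I+J)^{-1}$. Therefore
$$H^{(m+1)}_{m,m+1}=\frac{y'\tilde y}{(1+|y|^2)(1+|\tilde y|^2)-(y'\tilde y)^2}=\sum_{k=0}^\infty\langle\varphi_k(y),\varphi_k(\tilde y)\rangle.\tag{8}$$
The terms of this geometric series all have the same sign, and its sum is bounded by one in absolute value. We may thus take expectations term by term. Since $y,\tilde y$ are conditionally i.i.d., exchangeability gives
$$\mathrm EU_{m+1}=m(m+1)\,\mathrm E\sum_{k\ge0}|\mu_k|^2\ge0.\tag{9}$$

Replace $X$ by $cX$ and let $c\to\infty$. Then $H^{(m)}$ tends to the projection onto the column space of the data matrix, so $U_m\to Q_m-\operatorname{rank}V_m$ boundedly. This proves part (i).

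For part (ii), write $H=H^{(m)}$ and
$$R_j=\sum_{i\ne j}H_{ij},\qquad Y_j=\sum_{i\ne j}H_{ii}H_{ij},\qquad U^*=\sum_{i,j<m,\ i\ne j}H_{ij}.$$
Since $U_m=\sum_jR_j=2R_m+U^*$, exchangeability gives
$$\mathrm EU_m^2=m\mathrm E(R_mU_m)=2\,\mathrm E\sum_jR_j^2+m\mathrm E(R_mU^*).$$
Let $\mathbf 1$ be the vector of ones. Using $R_j=(H\mathbf 1)_j-H_{jj}$ and $H^2\le H$, we obtain
$$\sum_jR_j^2=|H\mathbf 1|^2-\Lambda_m-2\sum_jY_j\le q_m-\Lambda_m-2\sum_jY_j.$$
Together these give
$$2\,\mathrm E\Lambda_m\le2\,\mathrm Eq_m-\mathrm EU_m^2+m\mathrm E(R_mU^*-4Y_m).\tag{10}$$

It remains to bound the last term. For $i,j<m$,
$$H_{im}=\frac{z_i'y}{1+|y|^2},\qquad H_{ij}=z_i'z_j-\frac{(z_i'y)(z_j'y)}{1+|y|^2}.$$
With $s=\sum_iz_i$ and $\Gamma=ss'-\sum_iz_iz_i'$, it follows that
$$R_mU^*=\langle U_{m-1}s,\varphi_0(y)\rangle-\langle s\otimes\Gamma,\varphi_1(y)\rangle,$$
$$Y_m=\Big\langle\sum_i|z_i|^2z_i,\varphi_0(y)\Big\rangle-\Big\langle\sum_iz_i^{\otimes3},\varphi_1(y)\Big\rangle.$$

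Here $|s|^2=q_{m-1}$ and $\sum_iz_iz_i'\le I$. Hence $|U_{m-1}|$ and $|\Gamma|$ are at most $q_{m-1}+d$, and $\sum_i|z_i|^3\le d$. Consequently,
$$|\mathrm E_*(R_mU^*-4Y_m)|\le5(q_{m-1}+d)^{3/2}(|\mu_0|+|\mu_1|).$$
The Cauchy–Schwarz inequality, (9) and $5\sqrt2<8$ now turn (10) into (5). $\square$

**Proof of Theorem 2.** The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) and (v)$\Rightarrow$(vi) are immediate. The implication (vi)$\Rightarrow$(i) follows from Theorem 3(i), whose proof below does not use Theorem 2. We prove the remaining three.

*Proof that (iv) implies (i).* By (A) and (2), $Q_n\xrightarrow{d}Z$, where $\mathrm EZ=d$, $\operatorname{Var}Z=2d$ and $\mathrm EZ^3<\infty$. Fix $K$ and compute all statistics from $x_i=B_{n/K}X_i$. This leaves $Q_n$ unchanged. Write $o_*(1)$ for any quantity satisfying $\lim_{K\to\infty}\limsup_{n\to\infty}|\cdot|=0$.

*Step 1: moments of the penalized statistics.* Apply the notation of the preceding proof to the $x_i$, and let $h=H^{(m)}_{mm}=|y|^2/(1+|y|^2)$. Then
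$$|q_m-q_{m-1}|=\frac{\big|2s'y+|y|^2-(s'y)^2\big|}{1+|y|^2}\le2(1+q_{m-1})h^{1/2}.$$
Since $\mathrm Eh\le d/m$, Lemma 2(ii) shows that $q_{n-2},q_{n-1},q_n$ differ by $o_p(1)$ for fixed $K$.

We always have $q_n\le Q_n$, and $q_n\ge Q_n/(1+2/K)$ on the event in Lemma 2(i). For $m\in\{n-2,n-1,n\}$, every subsequential weak limit $(q,Z)$ of $(q_m,Q_n)$ therefore satisfies
$$0\le q\le Z,\qquad P\{q<Z/(1+2/K)\}\le16d/K.$$
For $p=1,2,3$, this gives
$$0\le\mathrm EZ^p-\mathrm Eq^p\le\frac{2p}{K}\mathrm EZ^p+\sup_{P(F)\le16d/K}\mathrm E(Z^p1_F).$$
The right side tends to zero as $K\to\infty$, at a rate depending only on the law of $Z$. By Lemma 2(ii), $q_m^p$ is uniformly integrable for fixed $K$. Hence
$$\mathrm Eq_m^p=\mathrm EZ^p+o_*(1),\qquad p=1,2,3.$$

*Step 2: asymmetry and influence vanish.* For the same $m$, the variable $d-\operatorname{tr}H^{(m)}$ lies in $[0,d]$, and is at most $2d/K$ on the event in Lemma 2(i). Its second moment is thus $o_*(1)$. Step 1 now gives
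$$\mathrm EU_n=o_*(1),\qquad\mathrm EU_{n-1}^2=2d+o_*(1).$$
Inequality (5) with $m=n-1$ yields $\mathrm E\Lambda_{n-1}=o_*(1)$.

*Step 3: a nonrandom norming.* Keep $m=n-1$, and define
$$\alpha=m\mathrm E_*h^2,\qquad M=m\mathrm E_*\{\varphi_0(y)\varphi_0(y)'\}.$$
Then $\mathrm E\alpha=\mathrm E\Lambda_m=o_*(1)$. By (9), $\mathrm E|m\mu_0|^2\le\mathrm EU_n=o_*(1)$. Since $|\varphi_0(y)|^2=h-h^2$,
$$\mathrm E\operatorname{tr}M=\mathrm E\operatorname{tr}H^{(m)}-\mathrm E\alpha=d+o_*(1).$$
The first term in (8) is no larger in absolute value than the whole sum, so
$$\mathrm E|M|^2=m^2\mathrm E\langle\varphi_0(y),\varphi_0(\tilde y)\rangle^2\le m^2\mathrm E\big(H^{(n)}_{n-1,n}\big)^2\le\mathrm E|H^{(n)}|^2\le d.$$
It follows that
$$\mathrm E\big(\alpha+|m\mu_0|^2+|M-I|^2\big)=o_*(1).$$

Let $K=K_n\to\infty$ so slowly that this expectation tends to zero. For each $n$, fix a value of $(x_1,\ldots,x_{n-2})$ at which the variable inside is at most its mean. With the corresponding $G$, define the nonrandom matrix $A_n=GB_{n/K_n}$. For $y=A_nX$, we then have
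$$m\mathrm Eh^2\to0,\qquad m\mathrm E\varphi_0(y)\to0,\qquad m\mathrm E\varphi_0(y)\varphi_0(y)'\to I.$$
In particular, $m\mathrm Eh\to d$, and so $m\mathrm Eh^{3/2}\to0$ by the Cauchy–Schwarz inequality.

For fixed $\tau\in\mathbb R^d$,
$$\big|e^{i\tau'y}-1-i\tau'\varphi_0(y)+\tfrac12\{\tau'\varphi_0(y)\}^2\big|\le C_\tau h^{3/2}.$$
Indeed, the left side is $O(|y|^3)$ for $|y|\le1$ and is bounded elsewhere. Therefore $n(\mathrm Ee^{i\tau'A_nX}-1)\to-|\tau|^2/2$, which proves (i).

*Proof that (i) implies (v).* By (6), the vectors $x_i=A_nX_i$ satisfy
$$\max_i|x_i|\xrightarrow{p}0,\qquad\sum_ix_ix_i'\xrightarrow{p}I.\tag{11}$$
In particular, $A_n$ is eventually nonsingular. Uniformly for bounded $\lambda$,
$$\sum_i\log(1+\lambda'x_i)=\lambda'A_nS_n-|\lambda|^2/2+o_p(1).$$
With probability tending to one, this concave function is larger at $A_nS_n$ than anywhere on the unit sphere around that point. Its maximum then lies inside the sphere, so $W_n=|A_nS_n|^2+o_p(1)$.

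*Proof that (i) implies (ii).* For a fixed law, this is due to [23]; we include an argument for arrays. Put
$$D=(A_n'A_n)^{-1/2},\qquad C=(n\hat\Sigma_n)^{1/2},\qquad O=C^{-1}D,$$
where $\hat\Sigma_n$ is computed from the original data. As $A_nD$ is orthogonal, (i) and (11) give $D^{-1}S_n\xrightarrow{d}N(0,I)$ and $O'O\xrightarrow{p}I$. Hence
$$\Theta\equiv CD^{-1}-O=(O')^{-1}(I-O'O)\xrightarrow{p}0.$$
Moreover, $C\Theta D=C(C-D)+(C-D)D$. If $u,v$ are unit eigenvectors of $C,D$ with eigenvalues $a,b$, this identity gives
$$u'(I-O)v=\frac{b}{a+b}\,u'\Theta v.$$
Summing squares over the two eigenbases shows that $|I-O|\le|\Theta|$. Since $t_n=OD^{-1}S_n$, statement (ii) follows. $\square$

**Proof of Corollary 1.** A law in GDAN has a finite mean $\mu$, and $A_n(S_n-n\mu)\xrightarrow{d}N(0,I)$ for suitable $A_n$ [8, 15]. This proves sufficiency.

Conversely, condition (i) places the law in GDAN. If $\mu\ne0$, then
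$$Q_n\ge\frac{(\mu'S_n)^2}{\sum_i(\mu'X_i)^2}\to\infty\quad\text{almost surely},$$
because a finite first moment makes the denominator $o(n^2)$. This contradicts (iii). $\square$

**Proof of Theorem 3.** For part (i), put $p(w)=\limsup_nP(W_n>w)$. Suppose that, for every $c>0$, $p(w)\le\exp(-w/2+c\sqrt w)$ for all large $w$. We shall deduce (6) for $x=B_nX$.

For $0<\theta<1$, define
$$\Psi(\theta)=1+\frac\theta2\int_0^\infty e^{\theta w/2}p(w)\,dw.$$
Since $c\sqrt w\le(1-\theta)w/4+c^2/(1-\theta)$, we have $\Psi(\theta)\le C_c+4(1-\theta)^{-1}e^{c^2/(1-\theta)}$. As $c$ is arbitrary,
$$(1-\theta)\log\Psi(\theta)\to0\quad\text{as }\theta\uparrow1.\tag{12}$$

Let $\xi$ be one coordinate of $x$, and set $\eta=\max\{-1,\min(\xi,1)\}$ and $b_n=n\mathrm E\eta$. Lemma 2(i) gives $n\mathrm E\eta^2\le2d$. For real $\lambda$ with $|\lambda|\ge1$, formula (3) implies
$$\Pi_n(\lambda)\equiv\prod_i(1+\lambda\eta_i)_+\le\prod_i(1+\lambda\xi_i)_+\le e^{W_n/2}.\tag{13}$$

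The sequence $b_n$ is bounded. To see this, note that the event $\{\max_i|\eta_i|\le1/2\}$ has probability at least $(1-8d/n)^n$. On that event, (13) with $\lambda=\operatorname{sign}b_n$ gives
$$W_n/2\ge\lambda\sum_i\eta_i-\sum_i\eta_i^2=|b_n|+O_p(1).$$
An unbounded sequence $b_n$ would thus contradict $p(w)\to0$.

For fixed $\lambda$, it follows that $\mathrm E\Pi_n(\lambda)^2\le\exp(2\lambda b_n+2d\lambda^2)$ is bounded. So $\Pi_n(\lambda)^\theta$ is uniformly integrable, and integrating the tails in (13) gives
$$\limsup_n\mathrm E\Pi_n(\lambda)^\theta\le\Psi(\theta).\tag{14}$$

For a lower bound, we use
$$(1+u)_+^\theta\ge1+\theta u-(1-\theta)u^2+\theta(-1-u)_+,\qquad u\in\mathbb R.\tag{15}$$
For $u\le-1$, the right side equals $(1-\theta)(1-u^2)\le0$. For $u>-1$, concavity of the power $1-\theta$ gives
$$(1+u)^\theta\ge\frac{1+u}{1+(1-\theta)u}=1+\theta u-\frac{\theta(1-\theta)u^2}{1+(1-\theta)u},$$
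and the last denominator is at least $\theta$. This proves (15).

Fix $\varepsilon\in(0,1)$. Take any subsequence along which
$$b_n\to b,\qquad nP(\eta>\varepsilon)\to r_+,\qquad nP(\eta<-\varepsilon)\to r_-.$$
All three limits are finite. Suppose they are not all zero. Then one of $b+\varepsilon r_-$ and $-b+\varepsilon r_+$ is positive. After changing the sign of $\xi$ if necessary, assume $\kappa\equiv b+\varepsilon r_->0$. For $\lambda\ge1/\varepsilon$, independence, (14) and (15) give
$$\log\Psi(\theta)\ge\theta(\kappa\lambda-r_-)-2d(1-\theta)\lambda^2.$$
For $\theta$ near one, we may take $\lambda=\theta\kappa/\{4d(1-\theta)\}$. Then
$$\log\Psi(\theta)\ge\frac{\theta^2\kappa^2}{8d(1-\theta)}-r_-,$$
contrary to (12).

Thus $b_n\to0$ and $nP(|\xi|>\varepsilon)\to0$ for every coordinate and every $\varepsilon$. These give the first two conditions in (6). They also give $n\mathrm E\min(|x|^4,1)\to0$, by Lemma 2(i), so the third condition follows from (4). This proves part (i).

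For part (ii), let $x_i=A_nX_i$. For i.i.d. rows, convergence of the sum to $L_1$ implies joint convergence of the sum, the matrix $\sum_ix_ix_i'$, and the point process of summands away from zero, to $L_1$, $[L]_1$ and the jumps of $L$ [10, Chapters VI and VII]. In particular, $A_n$ is eventually nonsingular. By Skorohod representation, take this convergence to be almost sure.

The remainder $\log(1+u)-u+u^2/2$ is $O(|u|^3)$ near zero. For fixed $\lambda$, the total remainder from summands of norm at most $\varepsilon$ is therefore $O(\varepsilon)$. Treating the finitely many larger summands separately gives
$$g_n(\lambda)\equiv\sum_i\log(1+\lambda'x_i)\to g(\lambda),\qquad\lambda\in\mathcal D.$$
The set $\mathcal D$ is open and convex. By concavity, the convergence is locally uniform there. The function $g$ is strictly concave and tends to $-\infty$ at boundary points of $\mathcal D$.

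If $\{g\ge0\}$ is bounded, then $g$ has a unique maximizer in $\mathcal D$. Comparison on a small sphere around that point shows that $\sup g_n\to\sup g$.

Otherwise, this closed convex set contains a ray $\{su:s\ge0\}$ with $u\neq0$, and all $a_j=u'\Delta_j$ are nonnegative. Divide $g(su)\ge0$ by $s$ and let $s\to\infty$. Monotone convergence gives $u'\Sigma u=0$ and $\sum_ja_j\le u'L_1$. Some $a_j$ is positive because $[L]_1$ is nonsingular. Hence $g(su)\ge\sum_j\log(1+sa_j)\to\infty$, and $\sup g_n\to\infty=\sup g$. $\square$

**Proof of Theorem 4.** For part (i), Lemma 1 and Lemma 2(ii), with $K=1$, give constants $\ell_0$ and $b$ such that $x=B_\ell X$ satisfies $\ell|\mathrm E\bar x|\le b$ for every integer $\ell\ge\ell_0$.

Let $\ell_0\le\ell\le n$ and $K=n/\ell$, and use the observations $x_i=B_\ell X_i$. Apply Bernstein's inequality to $N_n$, to the coordinates of $\bar S_n$, and to the entries of $\sum_ix_ix_i'/(1+|x_i|^2)$. Outside an event of probability at most $Ce^{-cK}$,
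$$N_n\le3dK,\qquad|\bar S_n|\le(b+1)K,\qquad V_n\ge(K/2)I.$$
On this event, (7) gives
$$Q_n\le2S_n'\{(K/2)I+V_n\}^{-1}S_n\le\{6d+4(b+1)^2\}K.$$
As $\ell$ varies, $K$ covers $[1,n/\ell_0]$ up to a factor of two. Since $Q_n\le n$, part (i) follows after adjusting the constants.

For part (ii), convergence in law implies convergence of moments by part (i). Conversely, convergence of the two moments implies tightness. By part (i), every subsequential limit then has mean $d$, variance $2d$ and finite third moment. Theorem 2, applied along the subsequence, identifies the limit as $\chi^2_d$.

For part (iii), take $\ell=\lfloor n/w_n\rfloor$, $K=n/\ell\sim w_n$ and $x=A_\ell X$. Condition (6) holds with $\ell$ in place of $n$. For every vector $\lambda$, symmetric matrix $M$ and real $a$, it follows that
$$K^{-1}\log\mathrm E\exp\{\lambda'\bar S_n+\operatorname{tr}(M\bar V_n)+aN_n\}\to|\lambda|^2/2+\operatorname{tr}M.$$
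The limit is finite and differentiable everywhere. By the Gärtner–Ellis theorem [4, Theorem 2.3.6], $(\bar S_n,\bar V_n,N_n)/K$ satisfies a large deviation principle with speed $K$. Its rate is $|s|^2/2$ at $(s,I,0)$ and is infinite elsewhere.

When $\bar V_n$ is nonsingular, (1) gives
$$Q_n\le N_n+\bar S_n'\bar V_n^{-1}\bar S_n,$$
with equality if $N_n=0$. By (2), the threshold $w_n$ for $T_n^2$ corresponds to a threshold $(1+o(1))K$ for $Q_n$. The upper bound follows.

For the lower bound, $P(N_n=0)=e^{-o(K)}$. Conditionally on this event, the $x_i$ are i.i.d. and still satisfy (6) with $\ell$ in place of $n$. The same large deviation principle therefore applies conditionally, and the equality above gives the matching lower bound. $\square$

**Proof of Corollary 2.** For part (i), divide $[0,s_j]$ into $n_j$ equal intervals, and take the increments of $L$ as observations. For fixed $j$, their matrix of sums of squares converges in probability to $[L]_{s_j}$ as the mesh tends to zero. We may thus choose $n_j$ increasing so quickly that
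$$[L]_{s_j}^{-1/2}V_{n_j}[L]_{s_j}^{-1/2}\xrightarrow{p}I.$$
Now apply Theorem 2 along $n_j$.

For part (ii), the joint law of the block sums is within $n\beta(k_n)$ in total variation of the product of its marginals [24]. Assumption (A) and all six statements of Theorem 2 are unaffected by a change of law that tends to zero in total variation. $\square$

## References

[1] Cheng, C., Liu, Y. and Liu, Z. (2017). Empirical likelihood ratio under infinite second moment. *Comm. Statist. Theory Methods* **46**.

[2] Chistyakov, G. P. and Götze, F. (2004). Limit distributions of Studentized means. *Ann. Probab.* **32** 28–77.

[3] Dembo, A. and Shao, Q.-M. (2006). Large and moderate deviations for Hotelling's $T^2$-statistic. *Electron. Commun. Probab.* **11** 149–159.

[4] Dembo, A. and Zeitouni, O. (1998). *Large Deviations Techniques and Applications*, 2nd ed. Springer.

[5] Giné, E. and Götze, F. (2004). On standard normal convergence of the multivariate Student $t$-statistic for symmetric random vectors. *Electron. Commun. Probab.* **9** 162–171.

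[6] Giné, E., Götze, F. and Mason, D. M. (1997). When is the Student $t$-statistic asymptotically standard normal? *Ann. Probab.* **25** 1514–1531.

[7] Griffin, P. S. and Mason, D. M. (1991). On the asymptotic normality of self-normalized sums. *Math. Proc. Cambridge Philos. Soc.* **109** 597–610.

[8] Hahn, M. G. and Klass, M. J. (1980). Matrix normalization of sums of random vectors in the domain of attraction of the multivariate normal. *Ann. Probab.* **8** 262–280.

[9] Hjort, N. L., McKeague, I. W. and Van Keilegom, I. (2009). Extending the scope of empirical likelihood. *Ann. Statist.* **37** 1079–1111.

[10] Jacod, J. and Shiryaev, A. N. (2003). *Limit Theorems for Stochastic Processes*, 2nd ed. Springer.

[11] Kallenberg, O. (2002). *Foundations of Modern Probability*, 2nd ed. Springer.

[12] Kent, J. T. and Tyler, D. E. (1991). Redescending M-estimates of multivariate location and scatter. *Ann. Statist.* **19** 2102–2119.

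[13] Kitamura, Y. (1997). Empirical likelihood methods with weakly dependent processes. *Ann. Statist.* **25** 2084–2102.

[14] Logan, B. F., Mallows, C. L., Rice, S. O. and Shepp, L. A. (1973). Limit distributions of self-normalized sums. *Ann. Probab.* **1** 788–809.

[15] Maller, R. A. (1993). Quadratic negligibility and the asymptotic normality of operator normed sums. *J. Multivariate Anal.* **44** 191–219.

[16] Maller, R. A. and Mason, D. M. (2015). Matrix normalized convergence of a Lévy process to normality at zero. *Stochastic Process. Appl.* **125**.

[17] Maronna, R. A. (1976). Robust M-estimators of multivariate location and scatter. *Ann. Statist.* **4** 51–67.

[18] Martsynyuk, Yu. V. (2013). On the generalized domain of attraction of the multivariate normal law and asymptotic normality of the multivariate Student $t$-statistic. *J. Multivariate Anal.* **114**.

[19] Mason, D. M. (2005). The asymptotic distribution of self-normalized triangular arrays. *J. Theoret. Probab.* **18** 853–870.

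[20] Nordman, D. J., Bunzel, H. and Lahiri, S. N. (2013). A nonstandard empirical likelihood for time series. *Ann. Statist.* **41** 3050–3073.

[21] Owen, A. B. (1990). Empirical likelihood ratio confidence regions. *Ann. Statist.* **18** 90–120.

[22] Sepanski, S. J. (1994). Asymptotics for multivariate $t$-statistic and Hotelling's $T^2$-statistic under infinite second moments via bootstrapping. *J. Multivariate Anal.* **49** 41–54.

[23] Vu, H. T. V., Maller, R. A. and Klass, M. J. (1996). On the Studentisation of random vectors. *J. Multivariate Anal.* **57** 142–155.

[24] Yu, B. (1994). Rates of convergence for empirical processes of stationary mixing sequences. *Ann. Probab.* **22** 94–116.
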